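\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Dg}{\Delta_g}
\newcommand{\dg}{\nabla_g}
\newcommand{\eps}{\varepsilon}

\title[Lagrangian mean curvature flow at the critical phase]{Interior estimates and Liouville theorems for the Lagrangian mean curvature flow with critical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove interior gradient and curvature estimates for the graphical Lagrangian mean curvature flow in dimensions $n\ge3$ when the phase satisfies $|\Theta|\ge(n-2)\frac\pi2$. The estimates depend only on the oscillation of the potential, and this range of phases is optimal. Consequently, ancient solutions of quadratic growth are quadratic polynomials. The main tool is a weak Harnack inequality that needs no Hessian bound and holds whenever the phase lies in an interval of length $\pi$. It also shows that ancient flows and entire Hamiltonian stationary graphs with such a phase and linear gradient growth are special Lagrangian.
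\end{abstract}

\maketitle

\section{Introduction}

A function $u(x,t)$ is a potential for the \textit{Lagrangian mean curvature flow} if
\begin{equation}\label{flow}
u_t=\Theta,\qquad \Theta=F(D^2u):=\sum_{i=1}^n\arctan\lambda_i(D^2u).
\end{equation}
The graph $L_t=\{(x,Du(x,t))\}\subset\mathbb C^n$ has induced metric $g=I+(D^2u)^2$, \textit{phase} $\Theta$, and mean curvature vector $H=J\dg\Theta$ \cite{HL}. Equation \eqref{flow} makes $H$ the normal velocity of $L_t$. Static flows have the form $u(x)+ct$, where $u$ solves the \textit{special Lagrangian equation}
\begin{equation}\label{slag}
F(D^2u)=c.
\end{equation}
Along the flow, the phase solves the heat equation on $L_t$. The elliptic counterpart is the \textit{Hamiltonian stationary equation}
\begin{equation}\label{hs}
\Dg\Theta=0,
\end{equation}
which describes critical points of volume under Hamiltonian deformations \cite{Oh}.

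The value $\Theta_c=(n-2)\frac\pi2$ is called the \textit{critical phase}. Equation \eqref{slag} has interior Hessian estimates exactly when $|c|\ge\Theta_c$. We address the question of whether the flow is regular in the same range. The condition $\Theta\ge\Theta_c$ gives no lower bound on $D^2u$, and it is satisfied by nonflat entire special Lagrangian graphs, which are natural candidates for type II singularity models.

\subsection*{Notation} The following conventions hold throughout.
\begin{itemize}
\item[I.] The dimension is $n\ge3$, and all solutions are smooth.
\item[II.] We write $B_R=\{|x|<R\}\subset\R^n$ and $Q_R=B_R\times(-R^2,0]$. A solution of \eqref{hs} on $B_R$ is also regarded as a time independent function on $Q_R$.
\item[III.] The second fundamental form of the graph is $A$.
\item[IV.] For \eqref{flow}, a function $h$ is \textit{caloric} if it solves the heat equation on $L_t$, which reads $h_t=g^{ij}h_{ij}$. For \eqref{hs}, caloric means time independent with $\Dg h=0$. In both cases $\Theta$ is caloric.
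\end{itemize}
\medskip

Our first theorem answers the question above.

\begin{theorem}[Curvature Estimates]\label{curv}
Let $u$ solve \eqref{flow} on $Q_R$ with $|\Theta|\ge\Theta_c$ and $\osc_{B_R}u(\cdot,0)\le KR^2$. Then
\[
|A|(0,0)\le\frac{C(n,K)}{R}.
\]
\end{theorem}

\begin{corollary}\label{cor1}
Let $u$ solve \eqref{flow} with $|\Theta|\ge\Theta_c$.
\begin{itemize}
\item[(a)] If $u$ is defined on $B_1\times(-1,0)$, then $|A|$ is bounded on $B_{1/2}\times(-\frac12,0)$. Thus no interior curvature singularity forms at time $0$.
\item[(b)] If $u$ is defined on $\R^n\times(-\infty,0]$ and $|u(x,0)|\le C(1+|x|^2)$, then $u=P(x)+ct$ for a quadratic polynomial $P$.
\end{itemize}
\end{corollary}

The proof begins with a gradient bound, which we obtain for both equations.

\begin{theorem}[Gradient Estimates]\label{grad}
Suppose that $|\Theta|\ge\Theta_c$ on $Q_R$ and $\osc_{B_R}u(\cdot,0)\le KR^2$.
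\begin{itemize}
\item[(a)] If $u$ solves \eqref{flow}, then $|Du(0,0)|\le C(n)R(1+K)^{\frac{n-1}{n-2}}$.
\item[(b)] If $u$ solves \eqref{hs}, then $|Du(0)|\le C(n)R(1+K)^{\frac{n(n-1)}{n-2}}$.
\end{itemize}
\end{theorem}

\begin{remark}
The range of phases is optimal. For each $|c|<\Theta_c$, Fan-Li-Wang \cite{FLW} give explicit entire solutions of \eqref{slag} with uniformly bounded oscillation on $B_1$ and arbitrarily large gradient at the origin. These solutions have quadratic growth and are not quadratic. Hence Theorems \ref{curv} and \ref{grad} and Corollary \ref{cor1}(b) fail at every subcritical phase. The growth condition in Corollary \ref{cor1}(b) is also needed, because of the nonpolynomial entire solutions of Warren \cite{W2} at the critical phase; see also Li \cite{Li2}.
\end{remark}

The central part of the argument does not use criticality, and it gives a rigidity theorem that includes subcritical phases.

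\begin{theorem}[Liouville Property]\label{liou}
Let $u$ solve \eqref{flow} on $\R^n\times(-\infty,0]$, or \eqref{hs} on $\R^n$. Suppose that
\[
\sup\Theta-\inf\Theta\le\pi\qquad\text{and}\qquad\liminf_{R\to\infty}\frac1R\sup_{Q_R}|Du|<\infty.
\]
Then every bounded caloric function is constant. In particular, $\Theta$ is constant and the graph is a static special Lagrangian submanifold.
\end{theorem}

\begin{corollary}\label{cor2}
An entire solution of \eqref{hs} with $|\Theta|\ge\Theta_c$ and $|u|\le C(1+|x|^2)$ is a quadratic polynomial.
\end{corollary}

For \eqref{slag} with $|c|\ge\Theta_c$, interior gradient and Hessian estimates are due to Warren-Yuan \cite{WY} and Wang-Yuan \cite{WaY}. Extensions to a prescribed phase $\Theta(x)$ include the work of Bhattacharya-Mooney-Shankar \cite{BMS} for $C^2$ phase, and of Ding \cite{D2} and Chen-Zhou-Zhu \cite{CZZ} for Lipschitz phase. These results cannot be applied to the time slices of \eqref{flow}, whose phase has no a priori modulus of continuity.

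Regularity and long time existence for \eqref{flow} have been studied under bounds or convexity type conditions on the Hessian by Smoczyk-Wang \cite{SW}, Chau-Chen-He \cite{CCH}, Nguyen-Yuan \cite{NY}, Chau-Chen-Yuan \cite{CCY}, Tsai-Tsui-Wang \cite{TTW}, and Lee-Wang \cite{LW}. Bhattacharya-Warren-Weser \cite{BWW} proved a Liouville theorem for convex ancient solutions with restricted quadratic growth. If $\Theta\ge\Theta_c+\delta$ with $\delta>0$, the Lewy-Yuan rotation \cite{Y1,Y2} makes the flow uniformly parabolic, but the resulting estimates degenerate as $\delta\to0$. The content of Theorem \ref{curv} is that the bound is independent of $\delta$.

For \eqref{hs}, Warren \cite{W1} proved the Liouville property and a Bernstein theorem when $|\Theta|\ge\Theta_c+\delta$. The regularity of weak solutions is studied in \cite{CW,BO,BOS}. The result closest to ours is a recent theorem of Ding \cite{D3}, who used geometric measure theory to bound the curvature of Hamiltonian stationary graphs with $\Theta\ge\Theta_c$ in terms of $\sup|Du|$, and deduced a rigidity theorem. Theorem \ref{curv} is a parabolic counterpart. Theorem \ref{grad}(b) shows that Ding's estimate depends only on $\osc u$, and Corollary \ref{cor2} is the corresponding improvement of his rigidity theorem.

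\medskip

The proof of Theorem \ref{curv} rests on an alternative. If $\Theta-\Theta_c$ has a positive lower bound near the origin, we rotate. Otherwise it is small at one point, and a weak Harnack inequality makes it small on most of the cylinder at earlier times. The potential is then close to a static solution, which is smooth by \cite{WaY}, and the small perturbation theorem of Savin \cite{Sa} and Y.~Wang \cite{Wan} applies. This last step follows the compactness approach to Hessian estimates in \cite{Li1,Sh}.

The obstacle to a Harnack inequality is that the graph could contain a nearly vertical sheet, carrying much volume over a tiny set and almost disconnected from the rest. We exclude such sheets by an integral inequality for the minors of $D^2u$ (Lemma \ref{minors}). It uses their double divergence structure, and it can be viewed as a quantitative relative of Fu's uniqueness theorem \cite{Fu}. Deriving a Harnack inequality from indecomposability is an idea of Bombieri-Giusti \cite{BG}, used for Lagrangian graphs by Ding \cite{D1,D3}. Separating the sheets of a flow by their phase goes back to Neves \cite{Ne}.

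Theorem \ref{grad}(a) combines the H\"older estimate of Trudinger-Wang \cite{TW} with the two-point method of Ishii-Lions \cite{IL}. Theorem \ref{grad}(b) uses the Michael-Simon inequality \cite{MS} together with an identity from \cite{WaY}.

\subsection*{Organization} Section \ref{sec-prel} collects known facts and basic inequalities. Theorem \ref{grad} is proved in Section \ref{sec-grad}. Section \ref{sec-vol} contains the inequality for minors and the resulting volume estimates. The weak Harnack inequality and Theorem \ref{liou} follow in Section \ref{sec-liou}, and Theorem \ref{curv} and the corollaries in Section \ref{sec-curv}.

\section{Preliminaries}\label{sec-prel}

We set $V=\sqrt{\det g}$, $dv_g=V\,dx$, and $d\mu=dv_g\,dt$. Diagonalizing $D^2u$ shows that
\begin{equation}\label{basic}
e^{i\Theta}V=\det(I+iD^2u),\qquad |\dg f|\le|Df|\le V|\dg f|.
\end{equation}
Both equations are invariant under $u\mapsto-u$ and $u\mapsto\rho^{-2}u(\rho x,\rho^2t)$. Since $\Theta_c>0$ and $\Theta$ is continuous, we may assume $\Theta\ge\Theta_c$ whenever $|\Theta|\ge\Theta_c$.

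\subsection{The critical phase}

\begin{lemma}[{\cite{WaY,Y2}}]\label{alg}
The set of symmetric matrices $\{F\ge\Theta_c\}$ is convex. The eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ of a matrix in this set satisfy $\lambda_{n-1}>0$, $\lambda_{n-1}\ge|\lambda_n|$, and $\sigma_k(\lambda)\ge0$ for $1\le k\le n-1$.
\end{lemma}

Here $\sigma_k$ is the $k$-th elementary symmetric function. Thus $u$ is $(n-1)$-convex. Since $n-1>n/2$, the estimates of Trudinger-Wang give the following.

\begin{lemma}[{\cite[Theorems 2.7 and 3.1]{TW}}]\label{tw}
Let $F(D^2u)\ge\Theta_c$ on $B_4$. Then, for $x,y\in B_3$ and $1\le k\le n-1$,
\[
|u(x)-u(y)|\le C(n)|x-y|^{\frac{n-2}{n-1}}\osc_{B_4}u,\qquad
\int_{B_3}\sigma_k(D^2u)\,dx\le C(n)(\osc_{B_4}u)^k.
\]
\end{lemma}

The next lemma is \cite[Lemma 6.1]{BSWY}; for supercritical phases see \cite{CPW}. We include a short proof in the matrix form that we need.

\begin{lemma}\label{conc}
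For each $\Lambda>0$ there is $a=a(n,\Lambda)>0$ such that $-e^{-aF}$ is concave on the compact convex set $\mathcal K_\Lambda=\{S:\|S\|\le\Lambda,\ F(S)\ge\Theta_c\}$.
\end{lemma}

\begin{proof}
At a diagonal matrix, $D^2F[B,B]=-\sum_{i,j}(\lambda_i+\lambda_j)g^{ii}g^{jj}B_{ij}^2$, where $g^{ii}=(1+\lambda_i^2)^{-1}$. The terms with $i\ne j$ are nonpositive by Lemma \ref{alg}. With $y_i=g^{ii}B_{ii}$, we need $a(\sum y_i)^2+2\sum\lambda_iy_i^2\ge0$. By compactness, this holds for large $a$ provided that $\sum\lambda_iy_i^2>0$ whenever $\sum y_i=0$ and $y\ne0$.

That is clear if $\lambda_n\ge0$. If $\lambda_n<0$, the phase condition says $\sum_{i<n}\arctan\lambda_i^{-1}\le\arctan|\lambda_n|^{-1}$. The sum has at least two terms, so $\sum_{i<n}\lambda_i^{-1}<|\lambda_n|^{-1}$. The Cauchy-Schwarz inequality then gives $|\lambda_n|y_n^2<\sum_{i<n}\lambda_iy_i^2$.
\end{proof}

We will also use two regularity theorems.

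\begin{theorem}[{\cite{WaY}}]\label{wy}
Continuous viscosity solutions of $F(D^2u)=\Theta_c$ are smooth.
\end{theorem}

\begin{theorem}[{\cite{Wan}}]\label{small}
Let $G$ be a smooth function on symmetric matrices with $G(0)=0$ and $DG>0$ everywhere, and let $0<\alpha<1$. There are $\eps_1,C>0$, depending on $n,G,\alpha$, such that any solution of $w_t=G(D^2w)$ on $Q_1$ with $|w|\le\eps_1$ has parabolic $C^{2,\alpha}$ norm at most $C$ on $Q_{1/2}$.
\end{theorem}

\subsection{Energy and mean value inequalities}

Put $\kappa=1$ for \eqref{flow} and $\kappa=0$ for \eqref{hs}, so that the graph has normal velocity $\kappa H$. Let $D_t$ be the time derivative along the normal motion. For a function $f(x,t)$ we have $|D_tf|\le|f_t|+\kappa|H||Df|$, and if $f$ has compact support in $x$, then
\begin{equation}\label{var}
\frac d{dt}\int f\,dv_g=\int\big(D_tf-\kappa|H|^2f\big)\,dv_g.
\end{equation}
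When $\kappa=1$, the coordinates satisfy $(D_t-\Dg)x_i=0$, so $(D_t-\Dg)f=f_t-g^{ij}f_{ij}$. Hence caloric functions satisfy $(D_t-\Dg)h=0$ in both cases.

Given a caloric function $h\ge0$ and $0<\eps\le1$, we will work with
\begin{equation}\label{deff}
f=(1+h)^{-\eps}\in(0,1],\qquad (D_t-\Dg)f=-\frac{1+\eps}{\eps}\,\frac{|\dg f|^2}{f}.
\end{equation}

\begin{lemma}\label{energy}
Let $u$ solve \eqref{flow} or \eqref{hs} on $Q_s$, let $0<r<s$, and let $f$ be as in \eqref{deff}. Then
\[
\int_{Q_r}|\dg f|^2d\mu\le\frac{C(n)\,\eps}{(s-r)^2}\,\mu(Q_s),\qquad
\int_{Q_r}|H|^2d\mu\le\frac{C(n)}{(s-r)^2}\,\mu(Q_s).
\]
\end{lemma}

\begin{proof}
Let $0\le\eta\le1$ equal $1$ on $Q_r$ and vanish near the parabolic boundary of $Q_s$, with $|D\eta|^2+|\eta_t|\le C(s-r)^{-2}$. Apply \eqref{var} to $\eta^2f$ and integrate in time:
\begin{align*}
0&\le\int\Big(\eta^2(D_t-\Dg)f-2\eta\langle\dg\eta,\dg f\rangle+2f\eta D_t\eta-\kappa|H|^2\eta^2f\Big)d\mu\\
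&\le\int\Big(-\frac{\eta^2|\dg f|^2}{2\eps}+3|D\eta|^2+2|\eta_t|\Big)d\mu.
\end{align*}
This is the first inequality. For the second, take $\eps=1$ and $h=\Theta+n\frac\pi2\in(0,n\pi)$, so that $|\dg f|\ge c(n)|H|$.
\end{proof}

\begin{lemma}\label{sob}
Let $u$ solve \eqref{hs} on a ball $B$. For $\psi\in C^1_c(B)$,
\begin{equation}\label{sobolev}
\Big(\int|\psi|^{\frac{2n}{n-2}}dv_g\Big)^{\frac{n-2}n}\le C(n)\int|\dg\psi|^2dv_g.
\end{equation}
Write $X(x)=(x,Du(x))$. If $B_1(x_0)\subset B$, $f\ge0$, and $\Dg f\ge0$, then
\begin{equation}\label{moser}
f(x_0)^2\le C(n)\int_{\{|X-X(x_0)|<1\}}f^2\,dv_g.
\end{equation}
\end{lemma}

\begin{proof}
The Michael-Simon inequality \cite[Theorem 2.1]{MS}, applied to $|\psi|^{\frac{2(n-1)}{n-2}}$, bounds the left side of \eqref{sobolev} by $C(n)\int(|\dg\psi|^2+|H|^2\psi^2)\,dv_g$. Testing \eqref{hs} with $\psi^2\Theta$ gives $\int|H|^2\psi^2dv_g\le4\int\Theta^2|\dg\psi|^2dv_g$, and \eqref{sobolev} follows. Moser's iteration, with cutoff functions of $|X-X(x_0)|$, uses only \eqref{sobolev} and yields \eqref{moser}.
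\end{proof}

\begin{lemma}\label{mvi}
Let $u$ solve \eqref{flow} or \eqref{hs} on $Q_{4n}$, and let $f$ be as in \eqref{deff}. Suppose that $f(x_0,t_0)\ge\frac12$ for some $(x_0,t_0)\in Q_1$. Then
\[
\int_{B_{2n}}f(\cdot,t)\,dv_g\ge c(n)(t_0-t)^{n/2}\qquad\text{for every }t\in(-4,t_0).
\]
\end{lemma}

\begin{proof}
For \eqref{hs}, use \eqref{moser} and $f^2\le f$. For \eqref{flow}, we localize as in \cite{Ec}. Let $\psi=(1-|x-x_0|^2+2n(t_0-t))_+$. For $-4<t\le t_0$ it is supported in $B_{2n}$, and $(D_t-\Dg)\psi\le0$ where $\psi>0$. By \eqref{deff},
\[
(D_t-\Dg)(\psi^3f)\le-2\psi^3\frac{|\dg f|^2}f-6\psi f|\dg\psi|^2+6\psi^2|\dg\psi||\dg f|\le0.
\]
The weighted form of Huisken's monotonicity formula \cite{Hu,Ec}, which holds in any codimension, shows that
\[
t\longmapsto\int\psi^3f\,(4\pi(t_0-t))^{-n/2}\exp\Big(-\frac{|X-X(x_0,t_0)|^2}{4(t_0-t)}\Big)dv_g
\]
is nonincreasing. Its limit as $t\uparrow t_0$ is $f(x_0,t_0)$, and the lemma follows.
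\end{proof}

\section{Proof of the Gradient Estimates}\label{sec-grad}

By scaling and symmetry, we take $R=4$ and $\Theta\ge\Theta_c$.

\begin{proof}[Proof of Theorem \ref{grad}(a)]
Since $|u_t|<n\frac\pi2$, we have $\osc_{B_4}u(\cdot,t)\le C(n)(1+K)$ for $-1\le t\le0$. Put $\eps_0=(48n)^{-2}$. By Lemma \ref{tw}, we can choose
\[
\rho=c(n)(1+K)^{-\frac{n-1}{n-2}}\le\frac1{2n}
\]
such that $|u(x,t)-u(y,t)|\le\eps_0$ on the compact set
\[
\mathcal D=\{(x,y,t):|y|\le1,\ |x-y|\le\rho,\ -1\le t\le0\}.
\]
Let $\omega(s)=2s/\rho-s^2/\rho^2$. Then $\omega\ge0$ on $[0,\rho]$, $\omega(\rho)=1$, and $\omega''\le-4n$. We claim that
\[
\Phi(x,y,t)=u(x,t)-u(y,t)-\omega(|x-y|)-|y|^4+t\le0\qquad\text{on }\mathcal D.
\]
Setting $y=0$, $t=0$ and letting $x\to0$ then gives $|Du(0,0)|\le2/\rho$, as required.

Suppose that $\Phi$ has a positive maximum at $(x,y,t)$. Then $0<|x-y|<\rho$, $|y|^4<\eps_0$, and $t>-\eps_0$. In particular $\Phi_t\ge0$ there, that is,
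\begin{equation}\label{gap}
\Theta(y,t)-\Theta(x,t)\le1.
\end{equation}
Write $S=D^2u(x,t)$, $T=D^2u(y,t)$, and $e=(x-y)/|x-y|$. Note that $D^2|y|^4\le12|y|^2I\le\frac1{4n}I$. Given $\xi\in\R^n$ and $s\in\R$, move $x$ with velocity $\xi+se$ and $y$ with velocity $\xi$. The distance $|x-y|$ changes linearly, so the second derivative test gives
\begin{equation}\label{two}
S(\xi+se,\xi+se)\le T(\xi,\xi)+\frac{|\xi|^2}{4n}-4ns^2.
\end{equation}
With $\xi=0$ we get $S(e,e)\le-4n$. Hence $\lambda_n(S)\le-4n$ and
\[
\Theta(x,t)\le(n-1)\frac\pi2-\arctan(4n).
\]
By Lemma \ref{alg}, $S\ge4nI$ on the span $E$ of its first $n-1$ eigenvectors, so $e\notin E$. For each $\xi$, choose $s$ with $\xi+se\in E$. Since $|\xi+se|^2\ge|\xi|^2-(\xi\cdot e)^2$, inequality \eqref{two} yields
\[
T\ge4n(I-e\otimes e)-\frac1{4n}I,\qquad\text{and so}\qquad\Theta(y,t)\ge(n-1)\arctan(4n)-\frac14.
\]
As $\arctan(4n)\ge\frac\pi2-\frac1{4n}$, we find $\Theta(y,t)-\Theta(x,t)\ge\frac\pi2-\frac12>1$. This contradicts \eqref{gap}.
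\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}(b)]
As in \cite{WaY}, \eqref{basic} and Lemma \ref{alg} give
\[
\sum_{j=1}^n\frac V{1+\lambda_j^2}=\operatorname{Re}\Big(e^{-i\Theta}\sum_{j=1}^n\prod_{l\ne j}(1+i\lambda_l)\Big)\le n\sum_{k=0}^{n-1}\sigma_k.
\]
Apply \eqref{sobolev} to a cutoff function equal to $1$ on $B_2$ and supported in $B_3$. By Lemma \ref{tw},
\begin{equation}\label{hsvol}
\int_{B_2}dv_g\le C(n)(1+K)^{\frac{n(n-1)}{n-2}}.
\end{equation}
The function $u+(16K+1)|x|^2$ attains its minimum over $\overline B_1$ at an interior point $y$, where $|Du(y)|\le32K+2$. Suppose that $|Du(0)|\ge|Du(y)|+2m$ for an integer $m\ge0$. By continuity there are $x_0,\dots,x_m\in B_1$ with $|Du(x_l)|=|Du(y)|+2l$. The sets $\{|X-X(x_l)|<1\}$ are disjoint subsets of $B_2$. Each has volume at least $c(n)$, by \eqref{moser} with $f=1$. Thus $m\le C(n)\int_{B_2}dv_g$, and \eqref{hsvol} gives the estimate.
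\end{proof}

\section{Volume Estimates}\label{sec-vol}

The first lemma holds for every gradient graph. Its point is that $\int|f|\,dv_g$ appears with an arbitrarily small coefficient, however large $Du$ and the derivatives of the cutoff function may be.

\begin{lemma}\label{minors}
There are $C,N$, depending only on $n$, with the following property. Let $u,f$ be smooth functions on a ball $B$, let $\zeta\in C^\infty_c(B)$, and suppose that $|Du|\le\Lambda$ and $\|\zeta\|_{C^2}\le\Lambda$, where $\Lambda\ge1$. Then for $0<\delta\le1$,
\begin{equation}\label{key}
\Big|\int_B\zeta fe^{i\Theta}dv_g\Big|\le\delta\int_B|f|\,dv_g+C\Big(\frac\Lambda\delta\Big)^N\Big(\int_B|f|\,dx+\int_B|\dg f|\,dv_g\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{basic}, $e^{i\Theta}V$ is a linear combination of minors of $D^2u$ with constant coefficients. It therefore suffices to bound $|\int\zeta fm\,dx|$ by the right side of \eqref{key} for each $k\times k$ minor $m$. We use induction on $k$. The case $k=0$, in which $m=1$, is trivial.

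Let $m=\det(u_{ab})_{a\in\mathcal I,b\in\mathcal J}$ with $|\mathcal I|=|\mathcal J|=k\ge1$, and let $m^{ab}$ be its cofactors. In what follows, $a$ ranges over $\mathcal I$ and $b$ over $\mathcal J$. We have $km=\sum u_{ab}m^{ab}$. The minor $m$ is the Jacobian of $(u_b)$ in the variables $(x_a)$, and it is also the Jacobian of $(u_a)$ in the variables $(x_b)$. So Piola's identity holds in both indices:
\begin{equation}\label{piola}
\sum_a\partial_am^{ab}=0,\qquad\sum_b\partial_bm^{ab}=0.
\end{equation}
Moreover,
\begin{equation}\label{cof}
|m^{ab}|\le V,\qquad\Big|\sum_af_am^{ab}\Big|\le V|\dg f|,\qquad\Big|\sum_bf_bm^{ab}\Big|\le V|\dg f|.
\end{equation}
Indeed, up to sign, $m^{ab}dx$ is a wedge product of $n$ of the forms $dx_j,du_j$, each of which has $g$-length at most $1$. Each of the two sums, multiplied by $dx$, is up to sign the wedge product of $df$ with $n-1$ such forms.

Extend $u$ to a $\Lambda$-Lipschitz function on $\R^n$. Let $\tilde u$ be its mollification at a scale $\eps\le1$, and put $w=u-\tilde u$. Then
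\[
|w|\le\Lambda\eps,\qquad|Dw|\le2\Lambda,\qquad\|\zeta\tilde u_{ab}\|_{C^2}\le C(n)\Lambda^2\eps^{-3}.
\]
Using \eqref{piola}, integrate by parts in $x_a$, and then in $x_b$ in the term where the derivative fell on $\zeta$. Summing over $a$ and $b$, we obtain
\begin{align*}
k\int\zeta fm\,dx-\int(\zeta\tilde u_{ab})fm^{ab}dx&=\int\zeta fw_{ab}m^{ab}dx\\
&=\int\big(-\zeta w_bf_a+w\zeta_af_b+w\zeta_{ab}f\big)m^{ab}dx.
\end{align*}
By \eqref{cof}, the last integral has absolute value at most
\[
3k\Lambda^2\int_B|\dg f|\,dv_g+k^2\Lambda^2\eps\int_B|f|\,dv_g.
\]
Choose $\eps=\delta/(2k^2\Lambda^2)$. To each of the $k^2$ integrals $\int(\zeta\tilde u_{ab})fm^{ab}dx$, apply the induction hypothesis with $\zeta\tilde u_{ab}$, $C(n)\Lambda^2\eps^{-3}$, and $\delta/(2k^2)$ in place of $\zeta$, $\Lambda$, and $\delta$. All the resulting constants are bounded by $C(n)$ times a power of $\Lambda/\delta$. This completes the induction.
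\end{proof}

For the rest of this section and in Proposition \ref{harnack}, we assume that
\begin{equation}\label{standing}
u\text{ solves \eqref{flow} or \eqref{hs} on }Q_{4n},\qquad\osc_{Q_{4n}}\Theta\le\pi,\qquad|Du|\le M,
\end{equation}
where $M\ge1$. Choose a constant $\Theta_0$ such that $\theta=\Theta-\Theta_0$ satisfies $|\theta|\le\frac\pi2$. If $\cos\theta$ had a positive lower bound, we could remove the factor $e^{i\Theta}$ from \eqref{key} at once for $f\ge0$. The critical range $[\Theta_c,n\frac\pi2)$ has length exactly $\pi$, so we need the borderline case, which is where the equation enters.

\begin{proposition}\label{compare}
Assume \eqref{standing}. Let $1\le r<s<4n$ with $d=s-r\le1$. Let $f:Q_s\to[0,1]$ be measurable, and smooth in $x$. Then for $0<\delta\le1$,
\[
\int_{Q_r}f\,d\mu\le\delta\,\mu(Q_s)+C\Big(\frac M{\delta d}\Big)^N\Big(\int_{Q_s}f\,dx\,dt+\int_{Q_s}|\dg f|\,d\mu\Big),
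\]
where $C$ and $N$ depend only on $n$.
\end{proposition}

\begin{proof}
Denote the sum of the last two integrals by $\mathcal E$, and put $r'=(r+s)/2$. We apply Lemma \ref{minors} at each time, with cutoff functions $0\le\zeta\le1$ and $\Lambda=C(n)M/d^2$, and then integrate in time. Write $P(\delta)=C(M/(\delta d))^N$ for the resulting coefficient.

First take $B=B_s$ and $\zeta=1$ on $B_{r'}$. Multiply the integral in \eqref{key} by $e^{-i\Theta_0}$ and take its real part. Since $f\cos\theta\ge0$, for every $0<\delta'\le1$ we get
\begin{equation}\label{cos}
\int_{Q_{r'}}f\cos\theta\,d\mu\le\delta'\mu(Q_s)+P(\delta')\mathcal E.
\end{equation}
Next take $B=B_{r'}$ and $\zeta=1$ on $B_r$, replace $f$ by $f\sin\theta$, and take the imaginary part. Since $|\dg(f\sin\theta)|\le|\dg f|+f\cos\theta\,|H|$,
\begin{equation}\label{sin}
\int_{Q_r}f\sin^2\theta\,d\mu\le\frac\delta4\mu(Q_s)+P_1\mathcal E+P_1\int_{Q_{r'}}f\cos\theta\,|H|\,d\mu,
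\end{equation}
where $P_1=P(\delta/4)$. Let $\beta=c(n)\delta d^2$. By Lemma \ref{energy}, we can choose $c(n)$ so that $\beta\int_{Q_{r'}}|H|^2d\mu\le\frac\delta4\mu(Q_s)$. Because $0\le f\cos\theta\le1$,
\[
P_1f\cos\theta\,|H|\le\beta|H|^2+\frac{P_1^2}{4\beta}f\cos\theta.
\]
Now $1\le\cos\theta+\sin^2\theta$, so \eqref{sin} implies
\[
\int_{Q_r}f\,d\mu\le\frac\delta2\mu(Q_s)+P_1\mathcal E+\Big(1+\frac{P_1^2}{4\beta}\Big)\int_{Q_{r'}}f\cos\theta\,d\mu.
\]
Insert \eqref{cos} with $\delta'=\frac\delta2\big(1+\frac{P_1^2}{4\beta}\big)^{-1}$. The coefficient of $\mathcal E$ is again bounded by $C(n)$ times a power of $M/(\delta d)$.
\end{proof}

\begin{corollary}\label{vol}
Under \eqref{standing}, we have $\mu(Q_{3n})\le C(n)M^{N(n)}$.
\end{corollary}

\begin{proof}
With $f=1$ and $\delta=\frac12$, Proposition \ref{compare} gives
\[
\mu(Q_r)\le\tfrac12\mu(Q_s)+CM^N(s-r)^{-N},\qquad3n\le r<s\le3n+1.
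\]
Iterate along the radii $3n+1-\tau^j$, $j\ge0$, where $\tau^N=\frac34$. The resulting series converges, and the remainder tends to zero because $\mu(Q_{3n+1})$ is finite.
\end{proof}

\section{Proof of the Liouville Property}\label{sec-liou}

In this section $|\cdot|$ denotes the Lebesgue measure of a set.

\begin{proposition}[Weak Harnack Inequality]\label{harnack}
Assume \eqref{standing}. For each $0<\sigma<1$ there is $\Gamma=\Gamma(n,M,\sigma)\ge1$ with the following property. If $h\ge0$ is caloric on $Q_{4n}$ and $h(x_0,t_0)\le1$ for some $(x_0,t_0)\in Q_1$, then
\[
\big|\{(x,t)\in B_2\times(-4,t_0):h(x,t)>\Gamma\}\big|\le\sigma.
\]
\end{proposition}

\begin{proof}
It is enough to bound the measure by $C(n)\sigma$. Let $f=(1+h)^{-\eps}$, with $\eps\in(0,1]$ to be chosen. Constants $C$ below depend only on $n$ and $M$.
\begin{enumerate}
\item[Step 1.] The function $f$ is nearly constant on most time slices. By Lemma \ref{energy}, Corollary \ref{vol}, and the Cauchy-Schwarz inequality,
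\begin{equation}\label{smallgrad}
\int_{Q_{2n+1}}|\dg f|\,d\mu\le C\sqrt\eps.
\end{equation}
Let $\bar f(t)$ be the mean of $f(\cdot,t)$ over $B_{2n+1}$ with respect to $dx$. The Euclidean Poincar\'e inequality and \eqref{basic} give
\begin{equation}\label{poinc}
\int_{Q_{2n+1}}|f-\bar f(t)|\,dx\,dt\le C\sqrt\eps.
\end{equation}

\item[Step 2.] The mean $\bar f(t)$ is bounded below for most $t<t_0$. For $\tau\in(0,1)$, let
\[
Z=\{t\in(-4,t_0-\sigma):\bar f(t)\le\tau\}.
\]
We have $f(x_0,t_0)\ge\frac12$, so Lemma \ref{mvi} gives $\int_{B_{2n}}f(\cdot,t)\,dv_g\ge c_0:=c(n)\sigma^{n/2}$ for all $t\in Z$. Apply Proposition \ref{compare} to $f(x,t)\mathbf 1_Z(t)$ with $r=2n$ and $s=2n+1$. By Corollary \ref{vol} and \eqref{smallgrad},
\[
c_0|Z|\le C\delta+C\delta^{-N}(\tau+\sqrt\eps).
\]
Choose first $\delta$ and then $\tau$, depending on $n,M,\sigma$, so that $C\delta$ and $C\delta^{-N}\tau$ are both at most $c_0\sigma/3$. Then $|Z|\le\sigma$ whenever $\sqrt\eps\le\tau$.

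\item[Step 3.] Suppose that $t\in(-4,t_0-\sigma)\setminus Z$ and $f(x,t)<\tau/2$. Then $|f(x,t)-\bar f(t)|>\tau/2$. By \eqref{poinc}, the set of such points with $x\in B_2$ has measure at most $C\sqrt\eps/\tau$. Fix $\eps\le\tau^2$ so that this is at most $\sigma$. Outside a subset of $B_2\times(-4,t_0)$ of measure at most $(2|B_2|+1)\sigma$, we now have $f\ge\tau/2$, and hence $h\le(2/\tau)^{1/\eps}$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
By hypothesis, there are $M\ge1$ and $\rho_k\to\infty$ such that the functions $\rho_k^{-2}u(\rho_kx,\rho_k^2t)$ satisfy \eqref{standing}. Fix $0<\sigma<\min\{1,|B_2|\}$ and let $\Gamma$ be given by Proposition \ref{harnack}.

Suppose that $h$ is a bounded nonconstant caloric function. Normalize it so that $\inf h=0$ and $\sup h=1$, and put $h_k(x,t)=h(\rho_kx,\rho_k^2t)$. For large $k$, each of the nonnegative caloric functions $3\Gamma h_k$ and $3\Gamma(1-h_k)$ is at most $1$ at some point of $Q_1$. By Proposition \ref{harnack}, each is at most $\Gamma$ on $B_2\times(-4,-1)$ outside a set of measure at most $\sigma$. Since $2\sigma<3|B_2|$, there is a point at which $h_k\le\frac13$ and $1-h_k\le\frac13$, which is impossible.

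In particular, the bounded caloric function $\Theta$ is constant. For \eqref{flow} this gives $Du_t=0$, so the graph is static.
\end{proof}

\section{Proof of the Curvature Estimates}\label{sec-curv}

\begin{proof}[Proof of Theorem \ref{curv}]
We take $R=8n$ and $\Theta\ge\Theta_c$. Since $|u_t|<n\frac\pi2$, Theorem \ref{grad}(a), applied on translates of $Q_1$, gives $|Du|\le M=M(n,K)$ on $Q_{4n}$. As $\Theta_c\le\Theta<\Theta_c+\pi$, assumption \eqref{standing} holds.

\begin{enumerate}
\item[Step 1.] We first treat the strictly supercritical case by the rotation argument of \cite{Y2,CCY}. The claim is that, for $0<r,\delta\le1$,
\begin{equation}\label{super}
\Theta\ge\Theta_c+\delta\ \text{ on }Q_r\quad\Longrightarrow\quad|A|(0,0)\le C(n,M,r,\delta).
\end{equation}
We may decrease $\delta$ so that $\delta M\le r/2$. Each angle $\theta_i=\arctan\lambda_i$ lies in $(-\frac\pi2+\delta,\frac\pi2)$. Put $\gamma=\delta/n$ and define $\bar x+i\bar y=e^{-i\gamma}(x+iDu)$. Then
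\[
D_x\bar x=\cos\gamma\,I+\sin\gamma\,D^2u\ge\frac{\sin(\delta-\gamma)}{\sin\delta}\,I\ge\frac23I,
\]
and $|\bar x(0,t)|\le\gamma M\le r/6$. So, for each $t\in(-r^2,0]$, the map $x\mapsto\bar x$ is a diffeomorphism of $B_r$ onto a set containing $B_{r/2}$. Over $Q_{r/2}$, the rotated Lagrangians are graphs $\bar y=D\bar u(\bar x,t)$ with angles $\theta_i-\gamma$. Hence
\[
|D\bar u|\le1+M,\qquad\|D^2\bar u\|\le\cot\gamma,\qquad\bar\Theta:=F(D^2\bar u)=\Theta-\delta\ge\Theta_c.
\]
These graphs still move by mean curvature, so $D\bar u_t=D\bar\Theta$. After adding a function of $t$ to $\bar u$, we have $\bar u_t=\bar\Theta$ and $\bar u(0,0)=0$.

The equation $\bar\Theta_t=\bar g^{ij}\bar\Theta_{ij}$ is uniformly parabolic. The Krylov-Safonov theorem \cite{KS} therefore gives an interior H\"older estimate for $\bar\Theta$. By Lemma \ref{conc}, $G_0=-e^{-aF}$ is concave on the set $\mathcal K_{\cot\gamma}$, which contains the values of $D^2\bar u$. The infimum of the tangent planes of $G_0$ at points of this set is a concave, uniformly elliptic operator that agrees with $G_0$ there. We apply the Evans-Krylov and Caffarelli estimates \cite[Theorems 6.6 and 8.1]{CC} to $G_0(D^2\bar u)=-e^{-a\bar\Theta}$ at each fixed time. They give a uniform interior $C^{2,\alpha}$ bound for $\bar u(\cdot,t)$, for some $\alpha>0$.

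Since $\bar u_t$ is bounded, interpolation shows that $D^2\bar u$ is also H\"older continuous in $t$, with exponent $\alpha/(2+\alpha)$. The Schauder estimate for the linear equations $(\bar u_k)_t=\bar g^{ij}(\bar u_k)_{ij}$ now bounds $D^3\bar u$ on $Q_{r/4}$. This cylinder contains $(\bar x(0,0),0)$, and $|A|\le|D^3\bar u|$. Thus \eqref{super} holds.

\item[Step 2.] Suppose that the theorem is false. Then there are solutions $u_j$ of \eqref{flow} satisfying \eqref{standing} with the same $M$, such that
\[
u_j(0,0)=0,\qquad\varphi_j:=\Theta_j-\Theta_c\ge0,\qquad|A_j|(0,0)\to\infty.
\]
By \eqref{super}, $\inf_{Q_r}\varphi_j\to0$ for each fixed $r$. After passing to a subsequence, there are points $(x_j,t_j)\in Q_{1/j}$ with $\varphi_j(x_j,t_j)\le1/j$. Proposition \ref{harnack}, applied to $h=j\varphi_j$, gives for each $\sigma\in(0,1)$
\[
\big|\{(x,t)\in Q_2:\varphi_j>\Gamma(n,M,\sigma)/j\}\big|\le\sigma+|B_2|j^{-2}.
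\]
Thus $\varphi_j\to0$ in measure on $Q_2$. Since $0\le\varphi_j<\pi$, it follows that $\partial_tu_j\to\Theta_c$ in $L^1(Q_2)$.

The $u_j$ are uniformly Lipschitz in $(x,t)$. A subsequence therefore converges uniformly on $Q_2$, and its limit has the form $U(x)+\Theta_ct$. This limit is a viscosity solution of \eqref{flow}, so $U$ is a viscosity solution of $F(D^2U)=\Theta_c$ in $B_2$. By Theorem \ref{wy}, $U$ is smooth.

\item[Step 3.] Let $P$ be the second order Taylor polynomial of $U$ at the origin. The operator $G(S)=F(D^2P+S)-\Theta_c$ satisfies the hypotheses of Theorem \ref{small}. For $0<\rho<1$, the functions
\[
w_j(x,t)=\rho^{-2}\big(u_j(\rho x,\rho^2t)-P(\rho x)\big)-\Theta_ct
\]
solve $\partial_tw_j=G(D^2w_j)$ on $Q_1$, and
\[
\limsup_{j\to\infty}\|w_j\|_{L^\infty(Q_1)}\le C(n)\rho\,\|D^3U\|_{L^\infty(B_1)}.
\]
Since $G$ does not depend on $\rho$, we can fix $\rho$ so that the right side is less than the constant $\eps_1$ of Theorem \ref{small} with $\alpha=\frac12$. For large $j$, the $w_j$ are then uniformly bounded in the parabolic $C^{2,1/2}$ norm on $Q_{1/2}$. The Schauder estimate for the differentiated equation bounds $D^3w_j(0,0)$. Hence
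\[
|A_j|(0,0)\le|D^3u_j(0,0)|=\rho^{-1}|D^3w_j(0,0)|
\]
is bounded, which is a contradiction.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(a) Since $u_t$ is bounded, $u$ is bounded on $B_{3/4}\times(-1,0)$. Apply Theorem \ref{curv} on the translate of $Q_{1/4}$ based at any point of $B_{1/2}\times(-\frac12,0)$.

(b) Fix $(x_0,t_0)$. Since $u_t$ is bounded, $R^{-2}\osc_{B_R(x_0)}u(\cdot,t_0)$ stays bounded as $R\to\infty$. Theorem \ref{curv} gives $A(x_0,t_0)=0$. So each $u(\cdot,t)$ is a quadratic polynomial, and $Du_t=D\Theta=0$. Hence $D^2u$ and $u_t=\Theta$ are constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Theorem \ref{grad}(b), applied on $B_R(x)$ for $x\in B_R$, gives $\sup_{B_R}|Du|\le CR$ for $R\ge1$. The phase has oscillation at most $\pi$, so it is a constant $c$ by Theorem \ref{liou}. Corollary \ref{cor1}(b) now applies to $u(x)+ct$.
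\end{proof}

\begin{remark}
The constant in Theorem \ref{curv} comes from compactness and is not explicit. The theorem controls the geometry of $L_t$, and we make no claim of a bound for $D^2u$, which would also require the tangent planes to stay away from the vertical. We do not know whether the condition $\osc\Theta\le\pi$ in Theorem \ref{liou} can be removed. It enters only through Proposition \ref{compare}.
\end{remark}

\end{document}
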